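# Linear stability of the Saffman–Taylor finger for small surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Saffman–Taylor finger in a Hele-Shaw channel is linearly stable for every sufficiently small surface tension $\sigma>0$, with no symmetry imposed on the disturbance. We first show that the nonlinear inner problem of selection theory has a least eigenvalue, and construct the corresponding finger, whose relative width exceeds $1/2$ by an amount of order $\sigma^{2/3}$. We then determine the spectrum of the linearized operator in a half-plane $\operatorname{Re}\omega\ge -c$, with $c>0$ independent of $\sigma$, in a space containing all bounded disturbances. It consists of two simple eigenvalues. One is zero and comes from translation. The other is negative, of order $\sigma^{1/3}$, and describes the return of the finger to the centerline. The main tools are an energy estimate on a line in the complex plane and a comparison argument for the Borel transform of the inner problem.

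## 1. Introduction

When air pushes a viscous liquid along a Hele-Shaw channel, the flat front breaks up and a single steady finger emerges. At high speed it fills about half of the channel [15]. Without surface tension there is an exact finger of every width, and all of them are unstable. The theory therefore has to explain why a small surface tension selects the width and why the selected finger is stable.

Selection was found numerically by McLean and Saffman [14] and Vanden-Broeck [20], and was explained by asymptotics beyond all orders in [4], [11], [16], [18]. Su [17] proved that steady fingers exist. Xie and Tanveer [22] rigorously reduced selection near width $1/2$ to the vanishing of a Stokes constant of a nonlinear differential equation. The zeros of that constant were known from numerical and asymptotic calculations; see also [21].

Stability has been more controversial. The front of the finger is locally unstable, and the largest local growth rate tends to infinity as $\sigma\to0$. Computations and formal arguments [1], [2], [7], [13], and in particular the matched asymptotics of Tanveer [19], indicate that the narrowest finger is stable nevertheless, because disturbances are swept away from the tip. The formal theory of Xu [23] predicts an oscillatory instability at small surface tension. Ye and Tanveer [24] proved stability of a translating near-circular bubble between distant walls and recorded the finger as an open problem. Later stability theorems for bubbles, such as [8], [9], also concern shapes near a circle or a sphere. We know of no earlier proof that a finger is stable.

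Here we prove linear stability in the disputed regime $\sigma\to0$.

Let the channel be $|y|<\pi$, and let the finger move in the $x$ direction with speed $1$. Its viscosity is neglected. In the frame of the finger, the liquid occupies a domain $\Omega$ with free boundary $\Gamma$, which is asymptotic to $y=\pm\lambda\pi$ as $x\to-\infty$. We write $z=x+iy$. The unit normal pointing into the liquid is regarded as a complex number $\nu$, arclength $s$ is oriented by $z_s=i\nu$, and the curvature is $\kappa=\nu_s/(i\nu)$. The potential $\phi$ of the laboratory velocity satisfies

$$\Delta\phi=0\ \text{ in }\Omega,\qquad \phi_y(x,\pm\pi)=0,\qquad \nabla\phi\to(\lambda,0)\ \ (x\to+\infty),\qquad \nabla\phi\to0\ \ (x\to-\infty),\tag{O.1}$$

$$\phi=\sigma\kappa,\qquad \partial_n\phi=\operatorname{Re}\nu\qquad\text{on }\Gamma.\tag{O.2}$$

Throughout, $\epsilon=(2\sigma)^{1/3}$. In our variables the inner equation of selection theory is

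$$\tfrac14(T\partial_T)^2r+r^{-2}=\tfrac14(T^2+\Lambda).\tag{1.1}$$

**Theorem 1.1.** *There is a least real number $\Lambda=\Lambda_0$ for which (1.1) has a solution holomorphic in some half-plane $\operatorname{Re}T>T_0$ with $Tr\to2$ as $|T|\to\infty$. It satisfies $1<\Lambda_0\le3/2$.*

Put $\Sigma=\{0<\operatorname{Im}\tau<\pi/2\}$ and $Z_0(\tau)=-\log(1-\cosh\tau)$. Then $Z_0$ maps $\Sigma$ onto the liquid region outside the half-width finger $x=\log\cos y$. The upper edge of $\Sigma$ goes to the finger, the real axis to the walls, and $\tau=0$ to $x=+\infty$.

**Theorem 1.2.** *For every sufficiently small $\sigma>0$, (O.1)–(O.2) has an analytic solution, symmetric about the centerline, with*
$$\lambda=\tfrac12+\tfrac18\Lambda_0\epsilon^2+O(\epsilon^{5/2}).$$
*Its liquid region is the image of $\Sigma$ under a conformal map $Z$ with $Z_\tau/Z_{0,\tau}=1+O(\epsilon^2)$ uniformly.*

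**Remark.** In the asymptotic theory, the branches of fingers correspond to the admissible values of $\Lambda$ in (1.1). The least value gives the narrowest branch, that of McLean and Saffman.

We parametrize $\Gamma$ by $\alpha=\operatorname{Re}\tau$, so that $ds/d\alpha=1+O(\epsilon^2)$. Let $q=\phi_s-x_s$ be the tangential velocity in the moving frame. The linearized equation for a normal displacement $\eta$ is

$$\eta_t=\mathcal A\eta:=-(q\eta)_s+\partial_n\chi,\qquad \chi|_\Gamma=-\sigma(\eta_{ss}+\kappa^2\eta)-\eta\operatorname{Re}\nu .\tag{A.1}$$

Here $\chi$ is harmonic in $\Omega$, has zero normal derivative on the walls, and is bounded as $x\to+\infty$, so the imposed flux is unchanged. Explicitly, with $D_\alpha=-i\partial_\alpha$,
$$\partial_n\chi=-|Z_\tau|^{-1}D_\alpha\tanh(\pi D_\alpha/2)\,\chi|_\Gamma .$$

**Definition 1.3.** Let $w(\alpha)=\cosh(\alpha/2)^{-1/2}$. The spaces $L^2_w$ and $H^j_w$ consist of the functions $\eta$ with $w\eta\in L^2(\mathbb R)$ and $w\eta\in H^j(\mathbb R)$. We consider $\mathcal A$ on $L^2_w$ with domain $H^3_w$.

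The space $L^2_w$ contains every bounded disturbance, and also those that grow slowly along the sides of the finger. Our main result is the following.

**Theorem 1.4.** *There are constants $c,\gamma_0,\sigma_0>0$ such that, for $0<\sigma<\sigma_0$ and the finger of Theorem 1.2, the spectrum of $\mathcal A$ in $\operatorname{Re}\omega\ge-c$ consists of exactly two algebraically simple eigenvalues:*

*(i) $\omega=0$, with the even eigenfunction $\operatorname{Re}\nu$;*

*(ii) a real eigenvalue $\omega_1=-\gamma_0\epsilon+o(\epsilon)<0$, with an odd eigenfunction.*

*The operator $\mathcal A$ generates an analytic semigroup, and there is a bounded linear functional $x_\infty$ such that*
$$\|e^{t\mathcal A}\eta-x_\infty(\eta)\operatorname{Re}\nu\|_{L^2_w}\le C_\sigma e^{\omega_1t}\|\eta\|_{L^2_w},\qquad t\ge0 .$$
*For even $\eta$, the factor $e^{\omega_1t}$ may be replaced by $e^{-ct}$.*

**Remark.** In particular there is no growing or neutrally oscillating mode at any frequency. The constant $C_\sigma$ is not claimed to be uniform, so the theorem is consistent with the large transient amplification described in [1]. We do not treat nonlinear stability or the higher branches.

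The idea of using a norm adapted to advection comes from [24]. For the finger, the suitable norm is that of the analytic continuation of $\eta$ to a line next to the channel walls. There the Saffman–Taylor growth becomes pure transport and surface tension is still dissipative. This confines any unstable mode to the inner region, as predicted in [19]. To analyze that region we use the Borel transform, whose role in such problems goes back to [4], [5]. The new steps are a shooting argument for the transform and a comparison function that excludes all $\operatorname{Re}\omega\ge0$ at once. No machine computation is used.

In §2 we rewrite the steady and linearized problems in the complex plane. In §3 we study the inner problem and prove Theorem 1.1. Theorem 1.2 is proved in §4 and Theorem 1.4 in §5. Three elementary verifications are collected in the Appendix. Constants $C$ are independent of $\epsilon$ unless we say otherwise.

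## 2. Equivalent equations

**Definition 2.1.** For a function $G$ of $\tau$, put $G^*(\tau)=\overline{G(\bar\tau+i\pi)}$. Thus $G^*=\bar G$ on $\operatorname{Im}\tau=\pi/2$, and $Z_0^*=-\log(1+\cosh\tau)$. The inner variables are
$$\zeta=\tau/\epsilon,\qquad \xi=\operatorname{Re}\zeta,\qquad T=-i\zeta,\qquad p=\frac2\epsilon\tanh\frac\tau2 .$$
For $\epsilon=0$ we set $p=\zeta$. Outside §3 and the Appendix, a prime means $d/d\zeta$. We write $\Sigma_\epsilon=\{\epsilon\le\operatorname{Im}\tau\le\pi/2\}$; its lower edge is the line $\operatorname{Im}\zeta=1$.

Let $h$ be holomorphic for $\epsilon<\operatorname{Im}\tau<2\pi-\epsilon$, real on $\operatorname{Im}\tau=\pi$, and decaying as $\alpha\to\pm\infty$. Then $h^*$ is real on the real axis. With $\mu=2\lambda-1=\Lambda\epsilon^2/4$, we look for the conformal map and the complex potential in the form

$$Z=Z_0-\mu Z_0^*+\epsilon^2h^*,\qquad W=Z-(1-\lambda)(Z_0+Z_0^*).\tag{2.1}$$

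Then $Z_\tau=-A\coth(\tau/2)$ and $Z^*_\tau=-B\tanh(\tau/2)$, where

$$A=1-\mu\tanh^2\frac\tau2-\epsilon^2h^*_\tau\tanh\frac\tau2,\qquad B=A^*=1-\frac\Lambda{p^2}-\frac{2h'}p .\tag{2.2}$$

The quantities $J=|Z_\tau|$, $\nu$ and $\kappa$ continue analytically from $\Gamma$ by

$$J=\sqrt{AB},\qquad \nu=\frac{2i}{\epsilon p}\sqrt{A/B},\qquad \kappa=\nu_z,\qquad\text{where }\ \partial_z=-\frac p{2A}\partial_\zeta,\quad Z_\tau=i\nu J .\tag{2.3}$$

**Lemma 2.2.** *Suppose that $Z$ is univalent up to the boundary of $\Sigma$ and that, on $\operatorname{Im}\tau=\pi/2$,*
$$\mathcal E:=h+h^*+\frac{ip}A\Big(\frac{\sqrt{A/B}}p\Big)'=0 .\tag{B.1}$$
*Then $\phi=\operatorname{Re}W$ solves (O.1)–(O.2).*

*Proof.* On the two real half-axes, $\operatorname{Im}Z=\pm\pi$ and $\operatorname{Im}W=\pm\lambda\pi$. On $\Gamma$ we have $\operatorname{Im}Z\to\pm\lambda\pi$ and $\operatorname{Im}(W-Z)=0$, which is the kinematic condition. The function
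$$W_z=1-(1-\lambda)\big(1+\tanh^2(\tau/2)\big)/A$$
equals $\lambda$ at $\tau=0$ and tends to $0$ as $|\alpha|\to\infty$. Finally, on $\Gamma$ we have $2\phi=\epsilon^2(h+h^*)$ and $\mathcal E=h+h^*-\epsilon\kappa$. ∎

**Note 2.3.** The last formula shows that $\mathcal E$ is real on $\operatorname{Im}\tau=\pi/2$, whether or not it vanishes. If we set $\epsilon=0$ and drop $h^*$, then $\partial_z=-\frac12T\partial_T$ and (B.1) becomes
$$h=r_z,\qquad r^{-2}=\tfrac14(T^2+\Lambda)-h_z,\tag{2.4}$$
where $r$ is the limit of $\epsilon\nu$. This gives (1.1).

For real $\eta$, write $\chi=\operatorname{Re}V$, with $V$ holomorphic in $|\operatorname{Im}\tau|<\pi/2$ and real on the real axis. We extend the map $\eta\mapsto V$ complex linearly.

**Lemma 2.4.** *Let $\mathcal Nu=u-\sigma(\nu^3u_z)_z$ and $u=\eta/\nu$. On $\Gamma$ we have $\mathcal Nu=-\chi-iq\eta$ and*
$$\nu^{-1}\mathcal A\eta=(\mathcal Nu+V)_z .\tag{B.2}$$
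*In terms of $m=J\eta$ and $v=p/(2A)$,*
$$-J\mathcal A\eta=(vm)'+\tfrac i2J^{-3}m'''+\mathsf b_2m''+\mathsf b_1m'+\mathsf b_0m+iV_\tau .\tag{B.3}$$
*The $\mathsf b_j$ are polynomials in $1/J$, $J'$, $\nu'/\nu$ and their derivatives. Every monomial contains $J'$, $\nu'/\nu$ or one of their derivatives.*

*Proof.* Since $\partial_s=i\nu\partial_z$,
$$\mathcal Nu=\eta/\nu+\sigma(\eta_{ss}-\eta\nu_{ss}/\nu).$$
The first assertion follows from $\nu_{ss}/\nu=i\kappa_s-\kappa^2$ and $q=\sigma\kappa_s+\operatorname{Im}\nu$. For real $\eta$ we have $\partial_n\chi=\partial_s\operatorname{Im}V$, and so $J\mathcal A\eta=-i(\mathcal Nu+V)_\tau$. Both formulas follow. ∎

The local part of (B.2) is a linearized Harry Dym equation. For the connection of that equation with Hele-Shaw flow, see [12].

## 3. The inner problem

In this section $\partial_z=-\frac12T\partial_T$, and a prime means $d/dk$. We write
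$$\mathcal L\varphi=\int_0^\infty e^{-kT}\varphi\,dk,\qquad I\varphi=\int_0^k\varphi,\qquad \mathcal K\varphi=\frac12\int_0^k(k^2+l^2)\varphi(l)\,dl,$$
and $*$ denotes convolution on $[0,k]$. Under $\mathcal L$, the operator $2\partial_z$ corresponds to $\varphi\mapsto(k\varphi)'$, and $T^{-2}(T\partial_T)^2T^{-1}$ corresponds to $\mathcal K$.

### 3.1. Equations in the Borel plane

**Definition 3.1.** Put $r=2f/T$ and $f=1-\mathcal Ld$, and define
$$b=1-Id,\qquad a=kb,\qquad M=2ka',\qquad N=Ia,\qquad F=-3d+3d*d-d*d*d .$$
Thus $r=2\mathcal Lb$, $r_z=\mathcal La'$, $4r_{zz}=T\mathcal LM$ and $f^3=1+\mathcal LF$.

Equation (1.1) says that $f^{-2}=1+\mathcal Lg$ with $g=\Lambda k-IM$. Equivalently,

$$\sum_{n\ge1}(n+1)d^{*n}=g=\Lambda k-k^2+2\mathcal Kd .\tag{3.1}$$

On any disc $|k|\le K$, (3.1) is solved for $d$ by contraction in a small ball of the norm $\sup e^{-\gamma|k|}|d|$, with $\gamma$ large. Indeed, the source and the norm of $\mathcal K$ are $O(1/\gamma)$, and convolution has norm at most $K$. Hence (3.1) has a unique continuous solution. It is entire in $(k,\Lambda)$, and $d=\frac\Lambda2k-\frac12k^2+O(k^3)$. The question is whether $d$ is exponentially bounded for $k>0$.

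**Lemma 3.2.** *The solution of (3.1) satisfies*
$$kd=\Lambda N-\frac12\int_0^kM(k-j)\big[(k+j)b(j)-Ib(j)\big]dj,\tag{3.2}$$
$$a''+d=-\Lambda a+\tfrac12M*a'+\tfrac k2(M-M*d).\tag{3.3}$$

*Proof.* We may compute with formal series in $1/T$. With $R=\mathcal Lb$ we have $R^{-2}=T^2+\Lambda-T\mathcal LM$. Insert this in $2R^{-2}R_T+(R^{-2})_TR=0$ and divide by $2T$. The result is
$$b-a'=\Lambda N-M*a+\tfrac12M*Ib-\tfrac12(kM)*b .$$
Since $b-a'=kd$, this is (3.2). Differentiation gives (3.3). ∎

### 3.2. A shooting argument

For $1\le\Lambda\le3/2$, let $(0,k_\Lambda)$ be the maximal interval on which
$$d>0,\qquad 0<M<2\Lambda.\tag{3.4}$$
On this interval $a$ increases, and $b$ is positive and decreases. Consequently, up to and including the endpoint,
$$0\le a'\le b\le1,\qquad Id\le1,\qquad M=2a-2k^2d\le2a,\qquad \theta:=ka/N-1\in(0,1).$$
Since $Ib(j)\ge jb(j)$ and $IM=2\theta N$, (3.2) gives
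$$kd\ge\Lambda N-\tfrac k2M*b\ge N(\Lambda-k\theta).\tag{3.5}$$

**Lemma 3.3.** *On $(0,k_\Lambda)$ we have $d\le\frac1{28}+\frac k2$ and $|F|\le F_1:=\frac19+\frac32k$.*

The proof is in §6.1.

**Lemma 3.4.** *Suppose $k=k_\Lambda<\infty$. Then:*

*(i) if $M(k)=0$, then $d(k)>0$ and $M'(k)<0$;*

*(ii) if $M(k)=2\Lambda$, then $M'(k)>0$;*

*(iii) if $d(k)=0$, then $d'(k)<0$.*

*Proof.* (i) Here $k^2d=a>0$. Since $M*a'\le2\Lambda a$, (3.3) gives $M'=2ka''<0$.

(ii) Now (3.3) reads
$$a''+d=\tfrac12M*a'+\tfrac k2(2\Lambda-M)*d\ge\Lambda E,\qquad E:=\int_0^k\min\{a'(j),kd(j)\}\,dj>0 .$$
Hence $M'/2\ge(2\Lambda-a)/k+k\Lambda E$. This is positive if $a\le2\Lambda$. Otherwise, at every $j$ with $a(j)\ge2\Lambda$,
$$kd(j)\ge\frac{a(j)-M(j)/2}j\ge\frac\Lambda j\ge a'(j).$$
Thus $E\ge a-2\Lambda$, and $M'>0$ because $k\ge a>2$.

(iii) Here $a''=-kd'$, so we must show that $a''>0$. We have $M(k)=2a(k)$ and $M\le2a$ on $(0,k)$. Therefore
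$$\tfrac k2(M-M*d)\ge k\,a'*b=a'*a+\tfrac12M*b .$$
Also $a'*a\ge b(k)N$, since $a(j)\ge jb(k)$. By (3.5), $\frac12M*b\ge\Lambda N/k$ and $\Lambda\le k\theta$; in particular $k>1$. Finally $M*a'=k\,a'*a'$. Thus (3.3) yields
$$a''\ge\frac Nk(a-\Lambda\theta)+\frac k2\,a'*a' .$$

Suppose $a''\le0$. Then $a\le\Lambda\theta\le\frac32\theta$. Moreover $a'*a'\ge2a-k$, because $0\le a'\le1$. Using $\Lambda\le k\theta$ and $N=k^2b/(1+\theta)$, we obtain
$$b-\frac12\le\frac{b(\theta^2-b)}{1+\theta},\tag{3.6}$$
where $b=b(k)$. Since $\theta<1$, this forces $b<0.62$.

By Lemma 3.3, $a(l)\ge l-l^2/28-l^3/4$, so $a(1)\ge\frac57$ and $N(1)\ge\frac{143}{336}$. For $1\le l\le k$ we have $a(l)\ge\max\{\frac57,bl\}$. Integration gives
$$\frac{2a^2}{1+\theta}=2bN\ge a^2+\frac{25}{49}-\frac{97}{168}b .$$
With $a\le\frac32\theta$ this implies
$$\frac94\,\frac{\theta^2(1-\theta)}{1+\theta}\ge0.51-0.58\,b .\tag{3.7}$$
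Inequalities (3.6) and (3.7) have no common solution with $0<\theta<1$ (see §6.2). ∎

**Proposition 3.5.** *There is $\Lambda_0\in(1,3/2]$ with $k_{\Lambda_0}=\infty$.*

*Proof.* Let $S_1$ be the set of $\Lambda\in[1,3/2]$ for which (i) occurs, and $S_2$ the set for which (ii) or (iii) occurs. By Lemma 3.4 and continuous dependence, these sets are disjoint and relatively open. By connectedness it suffices to show that $1\in S_2$ and $3/2\notin S_2$.

Let $\Lambda=1$. On $(0,k_\Lambda)$ we have $d\le\frac12(k-k^2)+\mathcal Kd$. The function $\frac k2-\frac{k^2}3$ is a supersolution, because $\frac3{16}k^4-\frac4{45}k^5\le\frac16k^2$. Hence $d\le\frac k2-\frac{k^2}3$. It follows that $k_\Lambda\le3/2$ and $a'\ge1-\frac34k^2+\frac49k^3>0$. So $1\in S_2$.

Let $\Lambda=3/2$ and $Y=k(\Lambda-k\theta)$. By (3.5), $Y\le k^2d/N$. Direct differentiation gives $k\theta'=1-\theta^2-k^3d/N$, and therefore $Y'\ge\Lambda-2k+k^2Y$. Since
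$$\int_0^\infty(\tfrac32-2l)e^{-l^3/3}dl=\tfrac32\,3^{-2/3}\Gamma(\tfrac13)-2\cdot3^{-1/3}\Gamma(\tfrac23)>1.93-1.88>0,$$
we get
$$e^{-k^3/3}Y(k)>\int_k^\infty(2l-\Lambda)e^{-l^3/3}dl\ge\frac2k\Big(1-\frac\Lambda k\Big)e^{-k^3/3}.\tag{3.8}$$
The last inequality holds for $k\ge\Lambda$, as one sees by differentiating both sides. In case (iii) we would have $k>\Lambda$ and $Y\le0$. In case (ii) we would have $k^2d=a-\Lambda$, $\Lambda\le a\le k$ and $N\ge ka/2$, hence $Y\le\frac2k(1-\Lambda/k)$. Both contradict (3.8). ∎

From now on $d,f,r,F$ refer to $\Lambda=\Lambda_0$, and we put $h_0=r_z$.

**Corollary 3.6.** *The function $r$ solves (1.1) in $\operatorname{Re}T>0$. In $\operatorname{Re}T\ge1$,*
$$|f-1|<0.37,\qquad \operatorname{Re}f^3\ge c_0>0,\qquad f=1+O(T^{-2}),\qquad h_0=O(T^{-1}),$$
*and the last two estimates may be differentiated any number of times.*

*Proof.* By (3.3), $d=(a-ka')/k^2$ and induction, all derivatives of $a$ and $d$ are polynomially bounded. Integration by parts in the Laplace integrals gives the decay estimates. Since $d>0$ and $Id\le1$, we have $|1-f(T)|\le1-f(\operatorname{Re}T)<1$, so $f\neq0$ and (1.1) holds. Finally $g\le\Lambda_0k$ gives $f(1)^{-2}\le5/2$. Hence $|f-1|<0.37<\sin(\pi/6)$ for $\operatorname{Re}T\ge1$. ∎

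### 3.3. The linearized inner equation and proof of Theorem 1.1

**Definition 3.7.** Let $\mathcal U$ be the class of functions $U=T^2\mathcal L\Theta$ with $e^{-\gamma k}\Theta\in L^1(0,\infty)$ for some $\gamma$. Put
$$\mathcal PU=U-\tfrac12(r^3U)_{zz},\qquad \mathcal B_1\varphi=\frac12\int_0^k(k^2-l^2)\varphi(l)\,dl,\qquad \mathcal B=k^3+\mathcal B_1 .$$

We have $T^{-2}\mathcal PU=\mathcal L[\Theta-\mathcal K(\Theta+F*\Theta)]$ and $(k\partial_k-1)\mathcal K=\mathcal B$. Hence the equation $\omega U=(\mathcal PU)_z$ becomes

$$k\Theta'-(1+2\omega)\Theta=\mathcal B(\Theta+F*\Theta),\qquad k>0 .\tag{3.9}$$

**Lemma 3.8.** *Let $\Psi=k(4e^{k^3/24}-3)$ and $\mathcal M\varphi=\mathcal B_1\varphi+\mathcal B(F_1*\varphi)$. Then*
$$k\Psi'-\Psi+\mathcal M\Psi\le0.97\,k^3\Psi,\qquad k\ge0 .$$

The proof is in §6.3.

Suppose that $\Theta$ solves (3.9) with $\operatorname{Re}\omega\ge0$, and let $\rho=|\Theta|/\Psi$. Where $\Theta\ne0$ we have $k|\Theta|'\ge(1+k^3)|\Theta|-\mathcal M|\Theta|$. Since $k\Psi'\ge\Psi$, Lemma 3.8 gives

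$$\rho'(k)\ge k^2\Big(\rho(k)-0.97\sup_{(0,k]}\rho\Big).\tag{3.10}$$

This inequality does not involve $\operatorname{Im}\omega$.

**Note 3.9.** If $\omega=0$ and $\Theta>0$, then (3.10) remains true when a nonnegative term is added to the right side of (3.9). In that case, if $\rho'>0$ near $k=0$, then $\rho'$ can have no first zero. Hence $\Theta$ grows at least as fast as $\Psi$, which is faster than any exponential.

**Proposition 3.10.** *Let $U\in\mathcal U$.*

*(i) If $\omega U=(\mathcal PU)_z$ and $\operatorname{Re}\omega\ge0$, then $U=0$.*

*(ii) If $\mathcal PU=T+\beta$ with $\beta\in\mathbb R$, then $\beta<0$. There is at most one $\beta$ for which such a $U$ exists.*

*Proof.* (i) By (3.9), $\Theta$ is $C^1$ for $k>0$ and exponentially bounded at infinity. So $\rho\to0$ as $k\to\infty$. Near zero, $k\Theta'-(1+2\omega+k^3)\Theta=O(k^2)$, and integration from $1$ down to $k$ gives $\Theta=O(k)$. Thus $\rho$ is bounded. If $\rho\not\equiv0$, choose a point where $\rho>0.97\sup\rho$. By (3.10), $\rho$ increases from that point on, a contradiction.

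(ii) Uniqueness follows from (i) with $\omega=0$. Differentiating (1.1) gives $\mathcal P(r^{-3}r_z)=T^2/8$. Since $(T^{-1})_z=T^{-1}/2$, it follows that
$$\mathcal P(8T^{-1}r^{-3}r_z)=T-T^{-1}(4r_{zz}+r_z)=T-\mathcal L(M+a).$$
The function $U-8T^{-1}r^{-3}r_z$ belongs to $\mathcal U$. Its transform satisfies
$$\Theta=\beta k+I^2(M+a)+\mathcal K(\Theta+F*\Theta).$$
So $\Theta$ is real and smooth, and $\Theta=\beta k+\frac12k^3+O(k^4)$. It solves (3.9) with $\omega=0$ and the additional term $I(k(M+a))\ge0$. If $\beta\ge0$, Note 3.9 gives a contradiction. ∎

**Proof of Theorem 1.1.** It remains to exclude a solution $\tilde r=2\tilde f/T$ with $\Lambda=\Lambda_0-\beta$, $\beta>0$. Cauchy's estimates and (1.1), applied twice, give $\tilde f-1=O(T^{-2})$ in a smaller half-plane. Hence $\tilde f=1-\mathcal L\tilde d$, where $\tilde d$ is an exponentially bounded solution of (3.1). Put
$$\Theta=g-\tilde g=\beta k+2\mathcal K(d-\tilde d)=\beta\big(k+\tfrac38k^4+\cdots\big).$$
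Since $\Psi=k+\frac16k^4+\cdots$, we have $\rho'>0$ near zero. From $\tilde f^{-2}=f^{-2}-\mathcal L\Theta$ we get
$$2\mathcal L(d-\tilde d)=f^3\mathcal L\Theta\,\Big(1+\sum_{n\ge1}\gamma_n(f^2\mathcal L\Theta)^n\Big),\qquad\gamma_n>0 .$$
As long as $\rho$ increases, Lemma 3.8 gives $F_1*\Theta\le\Theta$. Both $F$ and $-2d+d*d$ are at least $-F_1$. So the inverse transforms of $f^3\mathcal L\Theta$ and $f^2\mathcal L\Theta$ are nonnegative there, and the terms with $n\ge1$ add a nonnegative quantity to (3.9). By Note 3.9, $\Theta$ is not exponentially bounded, a contradiction. ∎

## 4. The steady translating finger

In this section norms are taken in $\xi$ on the line $\operatorname{Im}\zeta=1$, and $D=-i\partial_\xi$. Let $P$ be the projection onto positive frequencies and $L^2_+=PL^2$. This is the Hardy space of $\operatorname{Re}T>1$. It consists of the functions $\mathcal L\varphi$ with $e^{-k}\varphi\in L^2$. We shall use
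$$|p|\asymp\min(|\zeta|,1/\epsilon),\qquad |p'/p|+|\operatorname{Im}p|/|p|\le C\langle\xi\rangle^{-1}.$$

### 4.1. The linearized steady equation

**Definition 4.1.** For $\epsilon\ge0$, let $\mathcal X^j_\epsilon$ be the space of $u\in L^2_+$ with finite norm $\|u\|_{H^j}+\|u''/p\|_{H^j}$. For $\ell\in\mathbb C$ put
$$L_\epsilon(u,\ell)=u+e^{-\pi D/\epsilon}u+iP\Big[p\Big(\frac{f^3u'}{p^2}+\frac{\ell f^3}{2p^3}\Big)'\Big].$$
The second term is omitted when $\epsilon=0$.

**Lemma 4.2.** *Let $Lu=u+e^{-\pi D/\epsilon}u+P(c_2u''+c_1u'+c_0u)$, where*
$$|c_2|\asymp|p|^{-1},\qquad |\operatorname{Re}c_2|+|c_2'|+|c_1|+|c_0|\le C|p|^{-1}\langle\xi\rangle^{-1},\qquad\|c_2''\|_{H^1}\le C .$$
*Then there is $R$, independent of small $\epsilon\ge0$, such that*
$$\|u\|_{\mathcal X^0_\epsilon}\le C\big(\|Lu\|_{L^2}+\|u\|_{H^1(-R,R)}\big).\tag{4.1}$$

*Proof.* Integration by parts gives $\||p|^{-1/2}u'\|^2\le C\|u\|\,\|u\|_{\mathcal X^0_\epsilon}$. For frequencies $k<0<l$ we have $l^2\le(k-l)^2$, so
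$$\|(1-P)(c_2u'')\|\le C\|\widehat{c_2''}\|_{L^1}\|u\|\le C\|u\| .$$
Together these give $\|u\|_{\mathcal X^0_\epsilon}\le C(\|Lu\|+\|u\|)$.

Next take the real part of $\langle Lu,u\rangle$ and integrate by parts once. The operator $e^{-\pi D/\epsilon}$ is nonnegative. Splitting the remaining integrals at $|\xi|=R$, we get
$$\|u\|^2\le\|Lu\|\,\|u\|+CR^{-1}\|u\|^2_{\mathcal X^0_\epsilon}+C\|u\|^2_{H^1(-R,R)} .$$
Now choose $R$ large. ∎

By Corollary 3.6, the lemma applies to $L_\epsilon(\cdot,0)$ and to its formal adjoint.

**Proposition 4.3.** *For small $\epsilon\ge0$ and each $j$, the map $L_\epsilon:\mathcal X^j_\epsilon\times\mathbb C\to H^j\cap L^2_+$ is invertible. Its inverse is bounded uniformly in $\epsilon$.*

*Proof.* First let $\epsilon=0$ and $j=0$. Linearizing (2.4) shows that $L_0(u,\ell)=u-(r^3U)_z$, where $U=u_z/2-\ell/8\in\mathcal U$. If $L_0(u,\ell)=0$, then $\mathcal PU=-\ell/8$. Proposition 3.10(i) gives $U=0$, and then $\ell=0$ and $u=0$.

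To find the index of $L_0(\cdot,0)$, replace $f^3$ by $f^{3\vartheta}$, $0\le\vartheta\le1$. By (4.1) all these operators are semi-Fredholm. At $\vartheta=0$ we get a compact perturbation of $u\mapsto u+i(u'/\zeta)'$. With $u=\mathcal L\varphi$, the equation $u+i(u'/\zeta)'=\mathcal L\psi$ reads
$$\varphi=\psi+kG,\qquad G=I(k\varphi).$$
Thus $G'=k^2G+k\psi$. Its only exponentially bounded solution is
$$G(k)=-\int_k^\infty e^{(k^3-l^3)/3}\,l\,\psi(l)\,dl,$$
and $e^{-k}kG\in L^2$ by Schur's test. So the equation has a solution, necessarily unique, exactly when $G(0)=0$. Hence $L_0(\cdot,0)$ has index $-1$. The injective map $L_0$ has index $0$ and is invertible.

Suppose now that $\epsilon_n\to0$, $\|u_n\|_{\mathcal X^0_{\epsilon_n}}+|\ell_n|=1$ and $L_{\epsilon_n}(u_n,\ell_n)\to0$. Along a subsequence, $\ell_n$ converges and $u_n$ converges weakly in $L^2$ and strongly in $H^1_{\rm loc}$. Also $e^{-\pi D/\epsilon_n}u_n\rightharpoonup0$, and $L_{\epsilon_n}(0,1)\to L_0(0,1)$ in $L^2$. The limit lies in the kernel of $L_0$, and it is nonzero by (4.1). This contradiction shows that $L_\epsilon$ is uniformly bounded below.

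Suppose next that $0\ne\psi_n\in L^2_+$ is orthogonal to the range of $L_{\epsilon_n}$, with $0<\epsilon_n\to0$. The frequency argument in Lemma 4.2 gives $(1-P)(\bar c_2\psi_n)''\in L^2$. The adjoint equation then gives $\psi_n\in H^1$, and in turn $\psi_n\in H^2$. Normalize $\psi_n$ in $\mathcal X^0_{\epsilon_n}$ and apply (4.1) to the adjoint. We obtain a nonzero limit orthogonal to the range of $L_0$, which is impossible.

For $j\ge1$, apply (4.1) to difference quotients of $u$ and its derivatives, and use induction. ∎

### 4.2. Contraction map and proof of Theorem 1.2

Let $\Lambda=\Lambda_0+\ell$ and $h_+=h_0+u$, where $\ell$ is real, $u\in\mathcal X^6_\epsilon$ and $u(-\bar\zeta)=\overline{u(\zeta)}$. Define
$$h(\zeta)=h_+(\zeta)+\overline{h_+(\bar\zeta+2\pi i/\epsilon)} .$$
This function is real on $\operatorname{Im}\tau=\pi$. On $\operatorname{Im}\zeta=1$ we have $Ph=h_+$ and $Ph^*=e^{-\pi D/\epsilon}h_+$.

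On $\Sigma_\epsilon$, the functions $h-h_+$ and $h^*$ involve $h_+$ only at heights of order $1/\epsilon$. Their $j$-th derivatives therefore have $L^2$ norm at most $C\epsilon^j(\epsilon^{1/2}+\|u\|)$.

Let $\mathfrak A$ be the Banach algebra of bounded functions with derivative in $H^6$. From $(u'/p)'=u''/p-(p'/p)(u'/p)$ we get $\|u'/p\|_{H^7}\le C\|u\|_{\mathcal X^6_\epsilon}$. Also $1/p-1/\zeta=O(\epsilon)$ in $\mathfrak A$. So the real affine map $(u,\ell)\mapsto(A,B)$ satisfies, in $\mathfrak A$ and on bounded sets,

$$A=1+O(\epsilon^2),\qquad B=f^{-2}-\frac{2u'}p-\frac\ell{p^2}+O(\epsilon).\tag{4.2}$$

The nonlinear term of (B.1) is
$$\frac iA\Big[\big(\sqrt{A/B}\big)'-\frac{p'}p\sqrt{A/B}\Big],\qquad\text{with}\qquad\Big\|\frac{p'}p-\frac1\zeta\Big\|_{H^6}\le C\epsilon^{1/2}.$$
Hence $\Phi(u,\ell)=P\mathcal E$ maps a ball of fixed radius smoothly into $H^6$, with uniformly bounded second derivative, and it preserves the symmetry. By (2.4) and (4.2),
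$$\|\Phi(0,0)\|_{H^6}\le C\epsilon^{1/2},\qquad d\Phi(0,0)=L_\epsilon+O(\epsilon).$$
Proposition 4.3 and the contraction principle give a zero of $\Phi$ with
$$\|u\|_{\mathcal X^6_\epsilon}+|\ell|\le C\epsilon^{1/2}.$$

The estimates above hold on every horizontal line in $\Sigma_\epsilon$, so $\mathcal E$ belongs to the Hardy space of that strip. It has no positive frequencies, and by Note 2.3 it is real on the upper edge. Hence $\mathcal E=0$.

It remains to check univalence. As a function of $Z_0$, the difference $Z-Z_0$ has derivative $A-1=O(\epsilon^2)$ and imaginary part $O(\epsilon^2)$. Two points of $\overline{Z_0(\Sigma)}$ whose ordinates differ by at most $1$ can be joined in that set by a path of length at most $C$ times their distance. Thus $Z$ is injective for small $\epsilon$, and Lemma 2.2 completes the proof. ∎

**Note 4.4.** We record what is needed below. In $|\operatorname{Im}\tau|\le3$, $A=1+O(\epsilon^2)$ is holomorphic, real on the real axis, and tends to $1-\mu$ at infinity. On horizontal lines in $\Sigma_\epsilon$,
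$$J=f^{-1}+O(\epsilon^{1/2})\ \text{ in }\mathfrak A,\qquad \nu'/\nu=r'/r+O(\epsilon^{1/2})\ \text{ in }H^6 .$$
In particular $J'$, the $\mathsf b_j$, and their first two derivatives are $O(\langle\xi\rangle^{-1}+\epsilon^{1/2})$. Also $\epsilon\nu\to r$ locally uniformly in $\zeta$.

## 5. Evolution of small disturbances

The operator $\mathcal A$ preserves parity in $\alpha$. We work in the even class (sign $+$) or the odd class (sign $-$).

### 5.1. Preliminary lemmas

A Fourier multiplier in $\alpha$ whose symbol is bounded and holomorphic in $|\operatorname{Im}k|\le1/2$ is bounded on each of $L^2(e^{\pm\alpha/2}d\alpha)$, and hence on $L^2_w$. We also use that, uniformly for $1\le y\le\pi/2$,

$$w\,D_\alpha\tanh(yD_\alpha)\,w^{-1}-|D_\alpha|\quad\text{is bounded on every }H^j .\tag{5.1}$$

To see this, note that $k\tanh(yk)-|k|$ is bounded. The kernel of $D_\alpha\tanh(yD_\alpha)$ is $O(\alpha^{-2})$ at the origin and $O(e^{-|\alpha|})$ at infinity. Expand $w(\alpha)/w(\alpha')-1$ to first order in $\alpha-\alpha'$. The linear term gives a bounded function times a bounded multiplier, and the remainder gives an integrable kernel.

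**Lemma 5.1.** *For small $\sigma$, $\mathcal A$ generates an analytic semigroup on $L^2_w$. Its spectrum in $\operatorname{Re}\omega>-1/5$ consists of isolated eigenvalues of finite multiplicity.*

*Proof.* Use the inner product $\int w^2J^2\eta_1\bar\eta_2\,d\alpha$. We have $q=(1-\mu)J^{-1}\tanh\alpha$. The transport term contributes
$$-\int\Big(\tfrac12(q/J)_\alpha+\tfrac14(q/J)\tanh\tfrac\alpha2\Big)w^2J^2|\eta|^2d\alpha$$
to $\operatorname{Re}\langle\mathcal A\eta,\eta\rangle$, and the bracket tends to $\frac14+O(\epsilon^2)$ at infinity. By (5.1) and Gårding's inequality, the surface tension terms contribute at most $-c\sigma\|w\eta\|^2_{H^{3/2}}+C\sigma\|w\eta\|^2$. The remaining term has order one, and its coefficient $\operatorname{Re}\nu$ vanishes at infinity. Hence
$$\operatorname{Re}\langle\mathcal A\eta,\eta\rangle\le-\tfrac15\langle\eta,\eta\rangle-c'\sigma\|w\eta\|^2_{H^{3/2}}+C_\sigma\|\eta\|^2_{L^2(-R_\sigma,R_\sigma)} .$$
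Thus $-\mathcal A$ is sectorial, with domain $H^3_w$ by elliptic regularity. Moreover $\omega-\mathcal A$ is Fredholm of index zero for $\operatorname{Re}\omega>-1/5$, and invertible for large $\omega>0$. The analytic Fredholm theorem finishes the proof. ∎

**Definition 5.2.** Let $\mathcal Y$ be the set of $\eta$ of the given parity for which $m=J\eta$ extends holomorphically into $\Sigma_\epsilon$, with $wm$ uniformly bounded in $L^2$ on horizontal lines. On the line $\operatorname{Im}\zeta=1$ put
$$X[\eta](\xi)=\tfrac12w\,\big(m(\xi+i)\pm m(-\xi+i)\big),\qquad\|\eta\|_*=\|X[\eta]\|_{L^2(d\xi)} .$$
If $\eta$ is real on $\Gamma$, then $X[\eta]=w\operatorname{Re}m$.

From here on, norms are taken in $\xi$, and $D=-i\partial_\xi$.

**Lemma 5.3.** *Let $X=X[\eta]$.*

*(a) If $\eta\in\mathcal Y$, then $\|wm\|_{H^j}\le C\|X\|_{H^j}$ on every horizontal line in $\Sigma_\epsilon$, and $|wV_\tau|\le C\epsilon^{1/2}\|\eta\|_*$ for $|\operatorname{Im}\tau|\le1$.*

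*(b) If $\eta\in\mathcal Y$ is real, then on $\operatorname{Im}\zeta=1$*
$$\|w\operatorname{Im}m'-|D|X\|_{H^j}\le C\epsilon\|X\|_{H^j},\qquad\|w\operatorname{Im}V_\tau\|_{L^2}\le C\epsilon\|\eta\|_* .$$

*(c) If $\eta\in H^3_w$ and $(\omega-\mathcal A)\eta\in\mathcal Y$, then $\eta\in\mathcal Y$, $X\in H^3$, and (B.2)–(B.3) hold in $\Sigma_\epsilon$.*

*Proof.* For (a) and (b) we may take $\eta$ real. Let $y_0=\pi/2-\epsilon$. By reflection across $\Gamma$, the real and imaginary parts of $m$ at distance $y$ below the upper edge are obtained from $X/w$ by the multipliers
$$\frac{\cosh yD_\alpha}{\cosh y_0D_\alpha},\qquad -i\,\frac{\sinh yD_\alpha}{\cosh y_0D_\alpha}.$$
With (5.1) and $\partial_\xi=\epsilon\partial_\alpha$, this proves the claims about $m$.

Taking $y=0$ shows that every $\alpha$-derivative of $\eta$ on $\Gamma$ is $O(\epsilon^{1/2}\|\eta\|_*)$ in $L^2_w(d\alpha)$. By (A.1) the same is true of $V$ on lines $|\operatorname{Im}\tau|\le1$. The claims about $V$ follow, because $V$ is real on the real axis.

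In (c), (B.3) is a third-order linear differential equation for $m$ on the upper edge of $\Sigma_\epsilon$. For fixed $\epsilon$, its coefficients are bounded and holomorphic in $\Sigma_\epsilon$, and the leading one is bounded away from zero. The source, including $V_\tau$, lies in the weighted Hardy space of the strip. So the solution extends holomorphically. Gronwall's inequality on vertical segments gives the required bounds, with constants that depend on $\epsilon$ and $\omega$. ∎

**Lemma 5.4.** *Put $u_+=1+\nu^{-2}$, $u_-=-i\pi+\tau u_+$ and $\eta_\pm=\epsilon\nu u_\pm$. Then $\eta_\pm\in\mathcal Y\cap H^3_w$ is real on $\Gamma$ and has parity $\pm$, and*
$$\mathcal A\eta_+=0,\qquad\|\mathcal A\eta_-\|_*\le C\epsilon .$$
*As $\epsilon\to0$, we have $J\eta_+\to2/T$ and $J\eta_-\to-2\pi i/T$ locally uniformly, and $X[\eta_\pm]$ converges in $L^2$. The function $V$ belonging to $\eta_-/\epsilon$ satisfies $V_\tau\to-1$ locally uniformly in $\zeta$.*

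*Proof.* On $\Gamma$, $\eta_+=2\epsilon\operatorname{Re}\nu$ and $\eta_-=2\epsilon\operatorname{Re}(\tau/\nu)$. We have $J\eta_\pm=2iAu_\pm/p$, so $|wJ\eta_\pm|\le C\langle\xi\rangle^{-1}$, and the stated limits of these functions follow.

By (O.2), $\mathcal Nu_+=1+\nu^{-2}+2\sigma\nu_{zz}=2W_z$. This function is holomorphic in $\overline\Sigma$ and real on the real axis. By Lemma 2.4, the function $V$ belonging to $\nu u_+$ is therefore $-2W_z$, and $\mathcal A\eta_+=0$.

Next,
$$\mathcal Nu_-=-i\pi+2\tau W_z-Q,\qquad Q=\sigma\big[\big((\nu^3+\nu)\tau_z\big)_z-2\nu_z\tau_z\big].$$
On $\Gamma$, $Q=O(\sigma)$. On $\operatorname{Im}\zeta=1$, (2.3) and Note 4.4 give $|Q'|\le C\epsilon/|p|$, so $\|wQ_\tau\|_{L^2}\le C$.

Let $V$ belong to $\nu u_-$. The function $G=2\tau W_z+V$ is real on the real axis, and $\operatorname{Re}G=\operatorname{Re}Q$ on $\Gamma$. Hence $G$ and its $\tau$-derivatives are $O(\sigma)$ in $L^2_w(d\alpha)$ for $|\operatorname{Im}\tau|\le1$. The estimate follows from $J\mathcal A\eta_-=-i\epsilon(G-Q)_\tau$. The last assertion follows from $2W_z|_{\tau=0}=2\lambda\to1$. ∎

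### 5.2. A priori estimate

**Proposition 5.5.** *There are $c\in(0,1/5)$ and $C$ with the following property for all small $\epsilon$. Let $\operatorname{Re}\omega\ge-c$, $\gamma\in\mathbb C$, $\eta\in H^3_w$, and*
$$(\omega-\mathcal A)\eta+\gamma\eta_\pm=\psi\in\mathcal Y.\tag{5.2}$$
*If $m=J\eta$ vanishes at $\zeta=2i$, then $\|\eta\|_*+|\gamma|\le C\|\psi\|_*$.*

*Proof.* Lemma 5.3(c) applies. Evaluate (5.2) at $\zeta=2i$ by means of (B.3). The term containing $\omega$ vanishes there, and Cauchy's estimates give
$$|\gamma|\le C(\|\eta\|_*+\|\psi\|_*).$$
So if the proposition fails, there is a sequence of solutions with
$$\epsilon\to0,\qquad\liminf\operatorname{Re}\omega\ge0,\qquad\|X\|_{L^2}=1,\qquad\|\psi\|_*\to0,\qquad|\gamma|\le C .$$
We pass to subsequences without comment.

*Step 1: the energy identity.* Write $v=v_1+iv_2$ on $\operatorname{Im}\zeta=1$. Since $\epsilon v=\tanh(\tau/2)/A$ is real on the real axis,
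$$\tfrac12v_1'-v_1\frac{w'}w=\tfrac14\operatorname{sech}^2\frac\alpha2+\tfrac14\tanh^2\frac\alpha2+O(\epsilon^2)=\tfrac14+O(\epsilon^2),$$
$$|v_2|\le\tfrac12+O(\epsilon^2),\qquad v_2'=O(\epsilon).$$
For real $\eta$, take the real part of (B.3), multiply by $w$, and use Lemma 5.3(b). This expresses $X[\mathcal A\eta]$ linearly in terms of $X$, and the expression remains valid for complex $\eta$. Pairing it with $X$ gives

$$-\operatorname{Re}\langle X[\mathcal A\eta],X\rangle=\tfrac14\|X\|^2-\operatorname{Re}\int v_2\bar X\,|D|X+\tfrac12\int\operatorname{Re}(J^{-3})\,\big||D|^{3/2}X\big|^2+\mathcal R.\tag{5.3}$$

The remainder $\mathcal R$ has two parts. The first comes from the $\mathsf b_j$, from the $O(\epsilon)$ errors, and from $\operatorname{Im}(J^{-3})X'''$, whose leading part is skew. By integration by parts and Note 4.4, it is at most
$$C\|X\|_{H^1}\big\|(\langle\xi\rangle^{-1}+\epsilon^{1/2})(|X|+|X'|)\big\|_{L^2}.$$

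The second part is $\frac12\operatorname{Re}\langle[|D|^{3/2},\operatorname{Re}J^{-3}]X,|D|^{3/2}X\rangle$. In Fourier variables one sees that $[|D|^{3/2},G]$ maps $H^{1/2}$ to $L^2$ with norm at most $C\|G'\|_{H^2}$. Thus the commutator differs by $O(\epsilon^{1/2})$ from $[|D|^{3/2},\operatorname{Re}f^3]$. The latter is compact from $H^{3/2}$ to $L^2$, since $f^3-1$ decays.

It follows that $|\mathcal R|\le C\|X\|_{H^{3/2}}\|X\|_{H^1}$, and that $\mathcal R\to0$ if $X\rightharpoonup0$ in $H^{3/2}$.

By (5.2), the left side of (5.3) equals
$$-\operatorname{Re}\omega-\operatorname{Re}\langle\gamma X[\eta_\pm],X\rangle+o(1),$$
which is bounded above. Since $\operatorname{Re}J^{-3}\ge c_0/2$, interpolation shows that $X$ is bounded in $H^{3/2}$.

*Step 2: the weak limit is not zero.* Suppose $X\rightharpoonup0$. Then the left side of (5.3) is at most $o(1)$.

Let $X_K$ be the part of $X$ with frequencies $|k|\le K$, and put $\varphi=|D|^{3/2}X$, $\varphi_K=|D|^{3/2}X_K$. Then $\varphi_K\to0$ locally uniformly, while $J^{-3}-1=O(\langle\xi\rangle^{-2}+\epsilon^{1/2})$. Hence
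$$\int\operatorname{Re}(J^{-3})|\varphi|^2\ge\int\operatorname{Re}(J^{-3})\big(2\operatorname{Re}\varphi\bar\varphi_K-|\varphi_K|^2\big)=\|\varphi_K\|^2+o(1).$$
Let $n=\|X_K'\|$. Hölder's inequality gives $\|\varphi_K\|^2\ge n^3$, and $\|X'\|\le n+CK^{-1/2}$. So (5.3) yields
$$0\ge\tfrac14+\tfrac12(n^3-n)-CK^{-1/2}-o(1)\ge\tfrac14-3^{-3/2}-CK^{-1/2}-o(1).$$
This is false for large $K$, because $3^{-3/2}<1/5$.

*Step 3: passage to the inner problem.* By Lemma 5.3(a) with $j=1$, $m$ converges locally uniformly in $\operatorname{Re}T\ge1$ to some $m_0\in L^2_+$. By Step 2, $m_0\not\equiv0$.

Every term of (5.2) other than $\omega\eta$ is, after multiplication by $J$, locally bounded in $\operatorname{Re}T>1$. Hence $\omega$ is bounded and converges to some $\omega_0$ with $\operatorname{Re}\omega_0\ge0$.

Divide (5.2) by $\epsilon\nu$ and use (B.2). We have
$$\frac\eta{\epsilon\nu}=\frac{pm}{2iA}\to u_0:=\frac{Tm_0}2,\qquad \frac{V_z}\epsilon=O(\epsilon^{1/2})$$
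locally, and $u_\pm$ tends to a constant. Therefore $\omega_0u_0-\mathcal PU$ is constant, where $U=\partial_zu_0$. Since $T^{-2}U=-\frac14(m_0/T+\partial_Tm_0)$, we have $U\in\mathcal U$.

Differentiating and applying Proposition 3.10(i), we find $U=0$. So $m_0$ is a multiple of $1/T$. But $m_0$ vanishes at $T=2$, so $m_0=0$, a contradiction. ∎

### 5.3. Proof of Theorem 1.4

By Lemma 5.1 we need only consider eigenvalues. By Lemma 5.3(c), eigenfunctions and generalized eigenfunctions belong to $\mathcal Y$.

*Location.* Let $\mathcal A\eta=\omega\eta$ with $\eta\ne0$ and $\operatorname{Re}\omega\ge-c$. By Proposition 5.5, $\eta$ does not vanish at $\zeta=2i$. We may therefore normalize it as $\eta=\eta_\pm+\tilde\eta$, with $\tilde\eta$ vanishing there. Then $(\omega-\mathcal A)\tilde\eta+\omega\eta_\pm=\mathcal A\eta_\pm$, and so
$$\|\tilde\eta\|_*+|\omega|\le C\|\mathcal A\eta_\pm\|_*\le C\epsilon.\tag{5.4}$$
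In the even class this gives $\omega=0$ and $\eta=\eta_+$.

*Multiplicity.* Suppose that, in one class, the eigenvalues in $\operatorname{Re}\omega\ge-c$ have total algebraic multiplicity at least two. Take a corresponding two-dimensional invariant subspace. It contains an eigenfunction $\eta_\pm+\tilde\eta$ as above, and a nonzero $\eta_2$ vanishing at $\zeta=2i$. For one of these eigenvalues $\omega_2$ and some $\gamma$,
$$(\omega_2-\mathcal A)\eta_2+\gamma\eta_\pm=-\gamma\tilde\eta .$$
Proposition 5.5 and (5.4) give $\|\eta_2\|_*+|\gamma|\le C\epsilon|\gamma|$, which is impossible for small $\epsilon$.

*Existence of the odd eigenvalue.* Suppose the odd class has no spectrum in $|\omega|\le c$. For $|\omega|=c$ write $(\omega-\mathcal A)^{-1}\eta_-=\beta\eta_-+\tilde\eta$, with $\tilde\eta$ vanishing at $\zeta=2i$. Then
$$(\omega-\mathcal A)\tilde\eta+(\omega\beta-1)\eta_-=\beta\mathcal A\eta_-,$$
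so $\|\tilde\eta\|_*+|\omega\beta-1|\le C\epsilon|\beta|$. Hence
$$\|(\omega-\mathcal A)^{-1}\eta_--\omega^{-1}\eta_-\|_*\le C\epsilon .$$
Integrate over the circle. The resolvent term integrates to zero, and the balls of $\|\cdot\|_*$ are convex and closed in $L^2_w$. We get $\|\eta_-\|_*\le C\epsilon$, contrary to Lemmas 5.3(a) and 5.4.

Thus there is exactly one odd eigenvalue $\omega_1$ in $\operatorname{Re}\omega\ge-c$. It is real, because $\mathcal A$ is a real operator.

*Its sign.* By (5.4), every sequence $\epsilon\to0$ has a subsequence along which $\omega_1/\epsilon\to\gamma\in\mathbb R$ and $J\tilde\eta/\epsilon\to m_0\in L^2_+$, locally uniformly in $\operatorname{Re}T>1$. For $u=\eta/(\epsilon\nu)$ we then have
$$u=-i\pi+i\epsilon u_1+o(\epsilon),\qquad u_1=T-\tfrac i2Tm_0 .$$
By Lemmas 5.3(a) and 5.4, the function $V$ belonging to $\eta/\epsilon$ satisfies $V_\tau\to-1$. Hence $V_z=i\epsilon T/2+o(\epsilon)$.

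Divide $\omega_1u=(\mathcal Nu+V)_z$ by $i\epsilon$ and pass to the limit. This gives
$$\mathcal PU=T+2\pi\gamma,\qquad U=-2\partial_zu_1\in\mathcal U .$$
By Proposition 3.10(ii), $\gamma$ is negative and does not depend on the subsequence. We set $\gamma_0=-\gamma$.

*Decay.* By Lemma 5.1, the rest of the spectrum has spectral bound strictly less than $-c$. For an analytic semigroup the growth bound equals the spectral bound [6]. Splitting off the two simple eigenvalues gives the stated estimates. ∎

## 6. Appendix

### 6.1. Proof of Lemma 3.3

Let $d_1=\frac1{28}+\frac k2$. By (3.1), $d\le\frac g2\le\frac34k-\frac12k^2+\mathcal Kd$. We claim that $d_1$ is a supersolution on $[0,\frac65]$, that is,
$$E(k):=\frac k4-\frac{k^2}2+\frac{k^3}{42}+\frac{3k^4}{16}\le\frac1{28}.$$
For $k\le\frac12$ we have $E\le\frac k4-0.44k^2<0.0356$. On $[\frac12,\frac65]$ the function $E/k$ is convex and is less than $0.0295$ at both ends, so $E<0.0354$. Since $\frac1{28}>0.0357$, the claim holds. Thus $d\le g/2\le d_1$ on $[0,\frac65]$.

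For larger $k$, use $\frac g2=\frac\Lambda2k-ka+N$ together with $a\ge k^2d$ and $N\le k^2/2$. This gives
$$d\le\frac{3k+2k^2}{4(1+k^3)}\le0.6\qquad(k\ge\tfrac65).$$
Hence $d\le\min(d_1,0.64)$ on $(0,k_\Lambda)$.

Since $Id\le1$, we have $F\le3d*d\le3d_1$. It remains to show that $3d+d^{*3}\le3d_1$.

- For $k\le1.2$, the left side is at most $\frac32g\le3d_1$.
- For $1.2\le k\le1.6$, $d\le\frac34k$ gives $d^{*3}\le(\frac34)^3k^5/120<0.04$. So the left side is below $1.84<3d_1$.
- For $k\ge1.6$, the left side is at most $1.8+0.64<3d_1$.

Finally $3d_1\le F_1$. ∎

### 6.2. Incompatibility of (3.6) and (3.7)

The left side of (3.7) attains its maximum, which is less than $0.203$, at $\theta=(\sqrt5-1)/2$, and it decreases afterwards. The right side of (3.6) increases with $\theta$, and it decreases with $b$ for $b\ge\frac12$. We use the two inequalities alternately.

1. By (3.7), $b>\frac12$.
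2. By (3.6), $\theta^2>b$, so $\theta>0.7$.
3. The left side of (3.7) is then below $0.195$, so $b>0.54$.
4. At $(b,\theta)=(0.54,0.82)$ the right side of (3.6) is below $0.0393<0.04$. So $\theta>0.82$.
5. The left side of (3.7) is then below $0.15$, so $b>0.62$.
6. At $(b,\theta)=(0.62,1)$ the right side of (3.6) is $0.1178<0.12$. This contradicts (3.6). ∎

### 6.3. Proof of Lemma 3.8

Write $\Psi=\sum_{n\ge0}c_nk^{3n+1}$, where $c_0=1$ and $c_n=4/(24^nn!)$ for $n\ge1$. Since $\mathcal B_1k^j=k^{j+3}/((j+1)(j+3))$,
$$k\Psi'-\Psi+\mathcal M\Psi=\sum_{n\ge0}k^{3n+4}\Big[3(n+1)c_{n+1}+c_n\Big(\frac1{(3n+2)(3n+4)}+\alpha_nk+\beta_nk^2\Big)\Big],$$
where
$$\alpha_n=\frac{1+\frac1{(3n+3)(3n+5)}}{9(3n+2)},\qquad\beta_n=\frac32\cdot\frac{1+\frac1{(3n+4)(3n+6)}}{(3n+2)(3n+3)} .$$
For every $t>0$, the arithmetic–geometric mean inequality gives
$$\alpha_nk+\beta_nk^2\le x_n+y_nk^3,\qquad x_n=\frac{2\alpha_nt+\beta_nt^2}3,\quad y_n=\frac{\alpha_n}{3t^2}+\frac{2\beta_n}{3t}.$$
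For $n\ge2$ we have $\alpha_n\le0.043/(n+1)$ and $\beta_n\le0.19/(n+1)^2$. We choose $t$ as follows.

| $n$ | $t$ | $x_n\le$ | $y_n\le$ |
|---|---|---|---|
| $0$ | $1.7$ | $0.32$ | $0.11$ |
| $1$ | $2.5$ | $0.15$ | $0.015$ |
| $\ge2$ | $n+1$ | $0.1$ | $0.15/(n+1)^3$ |

The resulting coefficient of $k^{3n+4}$, divided by $c_n$, is
$$\frac{3(n+1)c_{n+1}}{c_n}+\frac1{(3n+2)(3n+4)}+x_n+\frac{c_{n-1}}{c_n}\,y_{n-1},$$
with no last term when $n=0$. It is at most
$$\begin{aligned}
&0.5+0.125+0.32&&(n=0),\\
&0.125+0.029+0.15+0.66&&(n=1),\\
&0.125+0.013+0.1+0.72&&(n=2),\\
&0.125+0.007+0.1+0.4&&(n\ge3).
\end{aligned}$$
Each of these sums is less than $0.97$. ∎

## References

For general background, see the reviews [3] and [10].

[1] D. Bensimon, Stability of viscous fingering, *Phys. Rev. A* 33 (1986).

[2] D. Bensimon, P. Pelcé and B. I. Shraiman, Dynamics of curved fronts and pattern selection, *J. Physique* 48 (1987).

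[3] D. Bensimon, L. P. Kadanoff, S. Liang, B. I. Shraiman and C. Tang, Viscous flows in two dimensions, *Rev. Mod. Phys.* 58 (1986).

[4] R. Combescot, V. Hakim, T. Dombre, Y. Pomeau and A. Pumir, Analytic theory of the Saffman–Taylor fingers, *Phys. Rev. A* 37 (1988).

[5] O. Costin, On Borel summation and Stokes phenomena for rank-1 nonlinear systems of ordinary differential equations, *Duke Math. J.* 93 (1998).

[6] K.-J. Engel and R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

[7] A. J. DeGregoria and L. W. Schwartz, A boundary-integral method for two-phase displacement in Hele-Shaw cells, *J. Fluid Mech.* 164 (1986).

[8] F. Gancedo, E. García-Juárez, N. Patel and R. M. Strain, Global regularity for gravity unstable Muskat bubbles, arXiv:1902.02318.

[9] F. Gancedo, E. García-Juárez, S. V. Haziot, N. Patel and R. M. Strain, Nonlinear stability of 3D Muskat bubbles, arXiv:2609.30197.

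[10] G. M. Homsy, Viscous fingering in porous media, *Annu. Rev. Fluid Mech.* 19 (1987).

[11] D. C. Hong and J. S. Langer, Analytic theory of the selection mechanism in the Saffman–Taylor problem, *Phys. Rev. Lett.* 56 (1986).

[12] L. P. Kadanoff, Exact solutions for the Saffman–Taylor problem with surface tension, *Phys. Rev. Lett.* 65 (1990).

[13] D. A. Kessler and H. Levine, Stability of finger patterns in Hele-Shaw cells, *Phys. Rev. A* 32 (1985).

[14] J. W. McLean and P. G. Saffman, The effect of surface tension on the shape of fingers in a Hele Shaw cell, *J. Fluid Mech.* 102 (1981).

[15] P. G. Saffman and G. I. Taylor, The penetration of a fluid into a porous medium or Hele-Shaw cell containing a more viscous liquid, *Proc. Roy. Soc. London A* 245 (1958).

[16] B. I. Shraiman, Velocity selection and the Saffman–Taylor problem, *Phys. Rev. Lett.* 56 (1986).

[17] J. Su, On the existence of finger solutions in Hele-Shaw equation, *Nonlinearity* 14 (2001).

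[18] S. Tanveer, Analytic theory for the selection of a symmetric Saffman–Taylor finger in a Hele-Shaw cell, *Phys. Fluids* 30 (1987).

[19] S. Tanveer, Analytic theory for the linear stability of the Saffman–Taylor finger, *Phys. Fluids* 30 (1987).

[20] J.-M. Vanden-Broeck, Fingers in a Hele-Shaw cell with surface tension, *Phys. Fluids* 26 (1983).

[21] X. Xie, Rigorous results in existence and selection of Saffman–Taylor fingers by kinetic undercooling, arXiv:1610.00076.

[22] X. Xie and S. Tanveer, Rigorous results in steady finger selection in viscous fingering, *Arch. Ration. Mech. Anal.* 166 (2003).

[23] J.-J. Xu, *Interfacial Wave Theory of Pattern Formation*, Springer, 1998.

[24] J. Ye and S. Tanveer, Global existence for a translating near-circular Hele-Shaw bubble with surface tension, *SIAM J. Math. Anal.* 43 (2011).
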